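\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcounter{num}
\theoremstyle{plain}
\newtheorem{theorem}[num]{Theorem}
\newtheorem{lemma}[num]{Lemma}
\newtheorem{prop}[num]{Proposition}
\newtheorem{corollary}[num]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[num]{\bf Definition}
\newtheorem{claim}[num]{\bf Claim}
\newtheorem{example}[num]{\bf Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\e}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{A first-order zero-one law for random subgroups of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that $G$ is acylindrically hyperbolic and has no non-trivial finite normal subgroup. We prove that, with probability tending to one, $k$ independent random walks on $G$ satisfy a given first-order formula if and only if a basis of the free factor $\F_k$ satisfies it in $G*\F_k$. The formula may have any number of quantifiers, the convergence is uniform in its parameters, and the rate is exponential for finitely supported walks.
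\end{abstract}

\tableofcontents

\section{Introduction}

The class of \emph{acylindrically hyperbolic groups} \cite{osin} contains the non-elementary hyperbolic and relatively hyperbolic groups, most mapping class groups, and $\mathrm{Out}(\F_n)$ for $n\ge2$. Each such group $G$ has a largest finite normal subgroup $E(G)$ \cite{dgo}. Maher and Sisto \cite{ms} proved that if $E(G)$ is trivial, then $k$ independent random walks are very likely to generate a hyperbolically embedded free subgroup. Free factors are the basic examples of hyperbolically embedded subgroups, so their theorem says that a random subgroup resembles a free factor in one particular respect.

We show that the resemblance extends to every property which can be expressed in first-order logic. Formulas are always in the language of groups, and $t=(t_1,\ldots,t_k)$ is a basis of the free group $\F_k$. Here is the statement for finitely supported walks; the general one is Theorem \ref{theorem:main}.

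\begin{theorem}\label{theorem:simple}
Let $G$ be acylindrically hyperbolic with $E(G)=\{1\}$. Let $w_n=(w_{1,n},\ldots,w_{k,n})$ be independent random walks of length $n$, whose step distribution has finite support generating $G$ as a semigroup. For every first-order formula $\phi(x_1,\ldots,x_k;y_1,\ldots,y_l)$ there are constants $K$ and $c<1$ such that, for all $n$ and all $g\in G^l$, the equivalence
\[ G\models\phi(w_n;g)\iff G*\F_k\models\phi(t;g) \]
holds with probability at least $1-Kc^n$.
\end{theorem}

In particular, every definable subset of $G^k$ has limiting probability zero or one, and the limit is the same for all random walks. This applies, for instance, to the mapping class groups of closed surfaces of genus at least three, and to $\mathrm{Out}(\F_n)$ for $n\ge3$. The constants do not depend on $g$, which may be far longer than the walks and may contain all of their possible values as subwords.

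Zero-one laws for first-order logic originate in work of Glebskii, Kogan, Liogonkii and Talanov \cite{gklt} and Fagin \cite{fagin} on finite structures. Osin \cite{osin2} proved a topological analogue for spaces of groups. Random subgroups of groups acting on hyperbolic spaces are also studied in \cite{tt,ah}, and Bradford and Sisto \cite{bs} treat single equations with constants.

Formulas of arbitrary complexity are understood in free and torsion-free hyperbolic groups, through the solution of Tarski's problem by Sela \cite{sela6,sela7} and Kharlampovich and Myasnikov \cite{km}, and in free products \cite{sela10}. The closest predecessors of Theorem \ref{theorem:simple} rest on that work. They are the theorem, due to Bestvina and Feighn and to Kharlampovich and Myasnikov \cite{km2}, that a definable subset of a free group is negligible or co-negligible, and Pillay's description \cite{pillay} of the generic type of a free group, which uses Sela's stability theorem \cite{sela8}. For general acylindrically hyperbolic groups, Andr\'e and Fruchter \cite{af} extended Merzlyakov's theorem \cite{merzlyakov}, and showed that $G$ and $G*\Z$ have the same $\forall\exists$-theory when $E(G)$ is trivial.

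We do not use any of these results on first-order theories. The identification of the limit in Theorem \ref{theorem:simple} involves showing that $G$ is an elementary subgroup of $G*\F_k$, so our argument recovers the elementary equivalence of non-abelian free groups. It borrows several ideas. Our systems of pairings are a form of the generalized equations of Makanin \cite{makanin} and the band complexes of Rips. Lemma \ref{lemma:restrict} is the transmission move of Agol, Hass and Thurston \cite{aht}, and Lemma \ref{lemma:arcs} is related to an observation of Plandowski and Rytter \cite{pr}. The use of periodicity to bound the number of long overlaps is modelled on Sela's bound for the number of rigid solutions \cite{sela3}.

\section{Background and main theorem}\label{section:background}

An isometric action of $G$ on a metric space is \emph{acylindrical} if for each $r$ there is an $N$ such that at most $N$ elements of $G$ move both of two given points by at most $r$, whenever these points are at least $N$ apart. A group is \emph{acylindrically hyperbolic} if it has an acylindrical action on a Gromov hyperbolic space with two independent loxodromic elements. We call a probability measure on $G$ \emph{generating} if the semigroup generated by its support is $G$. No moment condition is assumed in the following result.

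\begin{theorem}\label{theorem:main}
Let $G$ be a countable acylindrically hyperbolic group with $E(G)=\{1\}$, let $\mu_1,\ldots,\mu_k$ be generating measures, and let $\phi(x;y)$ be a first-order formula, where $x$ is a $k$-tuple. Let $w=(w_{1,n_1},\ldots,w_{k,n_k})$ be independent random walks with these step distributions, put $n=\min n_i$, and let $p(g)$ be the probability that the equivalence
\[ G\models\phi(w;g)\iff G*\F_k\models\phi(t;g) \]
fails. There are constants $K$, $\delta>0$ and $c<1$, independent of the $n_i$ and of the tuple $g$ in $G$, such that:
\begin{enumerate}
\item $p(g)\le Kn^{-\delta}$.
\item If the $\mu_i$ have finite support, then $p(g)\le Kc^n$.
\end{enumerate}
\end{theorem}

The hypothesis on $E(G)$ is needed, for the reason observed in \cite{ms}.

\begin{example}
Let $G=\Z/3\Z\rtimes\F_2$, where the action is non-trivial. A lazy simple random walk commutes with a generator of $\Z/3\Z$ with limiting probability $1/2$.
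\end{example}

\subsection{Generic sets}

Call a definable set $X=\{h\in G: G\models\phi(h;g)\}$ \emph{generic} if $G*\langle t\rangle\models\phi(t;g)$. By Theorem \ref{theorem:main}, this means that a random walk lies in $X$ with probability tending to one. The uniformity in the parameters gives these sets the main properties of generic sets in a connected stable group, although we assume nothing about the theory of $G$.

\begin{corollary}\label{cor:generic}
Let $G$ be as in Theorem \ref{theorem:main}, and let $\phi(x;y)$ be a formula in which $x$ is a single variable. There is a number $N$ with the following properties.
\begin{enumerate}
\item The set defined by $\phi(x;g)$ is generic if and only if $N$ of its left translates cover $G$. In particular, being generic is a definable condition on $g$.
\item Fix any $k$, and take $k$ independent random walks of length $n$ with generating step distributions. With probability tending to one, the following holds for all $g$ simultaneously: if $\phi(x;g)$ defines a non-generic set, then this set contains at most $N$ of the walks.
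\end{enumerate}
Furthermore, no proper definable subgroup of $G$ is generic, and none has finite index.
\end{corollary}

\subsection{Outline}

In Section \ref{section:words} we use a projection complex to assign a reduced word to each element of $G$, in such a way that triangles are tripods up to a bounded error. In Section \ref{section:estimates} we show that the word of a random walk has no long repetitions, and avoids any prescribed small set of long subwords.

Section \ref{section:systems} concerns finite systems of identifications between subwords. Such a system cuts the words into finitely many kinds of pieces, called arcs. The main point is that the essential part of any system on a given tuple belongs to a fixed increasing sequence of systems.

In Section \ref{section:replacement} we prove that, for a large enough system, replacing the long arcs by free letters does not change the truth value of a formula. The proof is by induction on the formula. The difficult step is to carry a witness for an existential quantifier back from the modified tuple to the original one. Finally, in Section \ref{section:proof} we show that a random walk is a single arc of the essential part of any system, so it may itself be replaced by a free letter.

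\subsection{Notation and standing assumptions}

From now on $G$ is a countable acylindrically hyperbolic group with $E(G)=\{1\}$. We write $\F(X)$ for the free group on a set $X$.

To avoid keeping track of constants, in Sections \ref{section:free} and \ref{section:replacement} we work in an ultrapower over a non-principal ultrafilter on $\N$. There, integers, words, subgroups and homomorphisms are \emph{internal}, i.e.\ ultraproducts of sequences of ordinary ones. By \L o\'s's theorem they obey the usual rules, including induction on length. An integer is \emph{finite} if it is represented by a bounded sequence, and \emph{infinite} otherwise, and we use the same terms for words according to their length. We write $a=O(b)$ if $a\le jb$ for some finite $j$, and $a=o(b)$ if $ja\le b$ for all finite $j$. Two lengths are \emph{comparable} if each is $O$ of the other. We shall use \emph{saturation}: countably many internal conditions have a common solution if every finite subfamily has one.

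\section{Reduced words}\label{section:words}

There is a loxodromic element $f$, for some acylindrical action of $G$, whose maximal virtually cyclic subgroup is $\langle f\rangle$ \cite[Lemma 6.18]{dgo}. This subgroup is malnormal and hyperbolically embedded, and its cosets satisfy the projection axioms of Bestvina, Bromberg and Fujiwara \cite{bbf,dgo}. We use the associated projection complex in the form given by Bestvina, Bromberg, Fujiwara and Sisto.

\begin{theorem}[{\cite[Sections 2--4]{bbfs}}]\label{theorem:bbfs}
There is a $G$-invariant quasi-tree $\cP$ with vertex set $G/\langle f\rangle$, on which $G$ has two independent loxodromic elements. Any two vertices are joined by a \emph{standard path}. Standard paths are embedded, and are preserved by $G$, by reversal and by passing to subpaths. For any vertices $X,Y,Z$, the standard path from $X$ to $Z$ consists of an initial segment of the one from $X$ to $Y$, at most three further edges, and a terminal segment of the one from $Y$ to $Z$.
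\end{theorem}

Let $P$ be the set of half-edges of $\cP$. As $\langle f\rangle$ is malnormal, $G$ acts freely on $P$. For $p,q\in P$, the \emph{interval} $[p,q]$ is the sequence consisting of $p$, the half-edges along the standard path from the vertex of $p$ to the vertex of $q$, and $q$, with repetitions omitted. We regard it as a path whose vertices are points of $P$, and write $d(p,q)$ for its number of edges. For a suitable constant $D$ we have:
\begin{enumerate}[({I}1)]
\item Intervals are preserved by the group, by reversal and by passing to subpaths.
\item The interval $[p,r]$ consists of an initial segment of $[p,q]$, at most $D$ edges, and a terminal segment of $[q,r]$.
\end{enumerate}
In particular $d(p,r)\le d(p,q)+d(q,r)+D$.

We call an orbit of points an \emph{object}, and an orbit of oriented edges a \emph{letter}. A \emph{word} is the sequence of letters along an edge path, and it is \emph{reduced} if the path is an interval. As the action is free, a word and a starting point determine the path. A letter may be equal to its own inverse, but it is never adjacent to its inverse in a reduced word.

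Choose a representative of each object. A word then has a \emph{value} $g\in G$, meaning that its path from a representative ends at the $g$-translate of a representative. Values multiply under concatenation, and there is exactly one reduced word with a given value and given initial and terminal objects. We suppress the objects from the notation, and write $|u|$ for the length of the reduced word corresponding to $u$. Group elements are identified with reduced words which begin and end at a fixed base object.

By (I1), the initial and terminal segments in (I2) have no edge in common even when they are taken as long as possible. Hence the sides of any triangle are labelled
\begin{equation}\label{eq:tripod}
A\,u\,B^{-1},\qquad B\,u'\,C^{-1},\qquad C\,u''\,A^{-1},\qquad\text{where } |u|,|u'|,|u''|\le D.
\end{equation}

Now adjoin countably many \emph{free letters} from each object to each object, together with formal inverses. We take their values to be a basis of a free group $\F_\infty$, and put
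\[ G^+=G*\F_\infty. \]
A word is reduced if its maximal subwords without free letters are reduced, and no free letter is adjacent to its inverse. By the normal form theorem for free products, this defines intervals on a free $G^+$-set $P^+$, which is a tree of copies of $P$ joined by edges labelled by free letters. Properties (I1), (I2) and \eqref{eq:tripod} still hold, and the words $u,u',u''$ contain no free letters.

\begin{lemma}\label{lemma:overlap}
If $XY$ and $YZ$ are reduced words and $|Y|\ge 2D+2$, then $XYZ$ is reduced.
\end{lemma}

\begin{proof}
Write $Y=Y_1Y_2$ with $|Y_i|>D$, and apply \eqref{eq:tripod} to the triangle with sides $XY_1$ and $Y_2Z$. These two sides have no common segment at their common vertex. So the third side passes through both ends of $Y$, in the right order, and it equals $XYZ$ by (I1).
\end{proof}

\section{Estimates for random walks}\label{section:estimates}

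Call a finitely supported measure on $G$ \emph{non-elementary} if the semigroup generated by its support contains two independent loxodromic elements of $\cP$. We use two facts about the corresponding walk $w_n$. There is a $\kappa>0$ such that $|w_n|\ge\kappa n$ outside an event of exponentially small probability \cite{mt,gouezel}. Also, $\sup_g\mathbb{P}(w_n=g)$ decays exponentially, since the support generates a non-amenable group \cite{dg}. By (I2) there is a constant $b$ such that $|w_n|\le bn$ always holds.

\begin{prop}\label{prop:walk}
Let $w_1,\ldots,w_k$ be independent walks of length $n$ with non-elementary step distributions, and let $\e>0$. There are $K$ and $c<1$ such that, for any finite set $\cW$ of words of length at least $\e n$, the following hold with probability at least $1-K(1+|\cW|)c^n$.
\begin{enumerate}
\item No word of $\cW$ is a subword of one of the $w_i^{\pm1}$.
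\item No word of length at least $\e n$ has two occurrences in $w_1^{\pm1},\ldots,w_k^{\pm1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Divide each walk into $N$ blocks of nearly equal numbers of steps, where $N$ is fixed and much larger than $b/\e$. Each block determines an interval of length at most $b\lceil n/N\rceil$. By repeated use of (I2), the interval of $w_i$ is a concatenation of subintervals of these, some perhaps empty, in their natural order, together with at most $ND$ exceptional edges. So for large $n$ any subinterval $J$ of length at least $\e n/4$ contains edges belonging to two blocks which are neither equal nor adjacent.

Suppose that $J$ is labelled by a word of $\cW$, and choose a block strictly between these two. Its increment is determined by the other increments, the word, and the positions of the two edges in their blocks and in the word. There are $|\cW|$ times polynomially many choices for the word, the blocks and the positions, and each has exponentially small probability. This proves the first statement.

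If a word of length at least $\e n$ occurs twice, then for large $n$ there are edge-disjoint subintervals $J,J'$ of length at least $\e n/4$ with equal or inverse labels. Indeed, if the two occurrences overlap, then their union is periodic or is its own inverse. Choose the two edges of $J$ so that the corresponding edges of $J'$ are not exceptional. A block strictly between the two in $J$ is not among those needed to pass between the two edges of $J'$. Its increment is again determined by the others, up to polynomially many choices.
\end{proof}

\section{Systems of pairings}\label{section:systems}

\subsection{Arcs}

A \emph{system} $S$ consists of a finite set of reduced words for $G^+$, regarded as disjoint labelled paths, together with finitely many marked vertices and finitely many \emph{pairings}. A pairing is a label-preserving identification of two subpaths of positive length, called its \emph{bases}. Either base may be read in either direction, and a pairing may be applied from either base to the other.

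The \emph{endpoints} of $S$ are the marked vertices and the ends of the words and bases. Their images under compositions of pairings are the \emph{cuts}. The cuts divide the words into \emph{pieces}, and pairings take pieces to pieces. Two edges or pieces are \emph{equivalent} if a composition of pairings takes one to the other, and an \emph{arc} is an equivalence class of pieces. We often identify an arc with one of its pieces, with a chosen orientation.

If a piece is equivalent to its own reverse, then it has a middle edge. Unless we say otherwise, we mark the ends of this edge in one piece of each such arc. After this, only pieces of length one are equivalent to their reverses.

We write $S\le S'$ if the words of $S$ belong to $S'$, the cuts of $S$ are cuts of $S'$, and $S$-equivalent oriented edges are $S'$-equivalent. Each arc of $S$ is then a word in the arcs of $S'$. The union of two systems is denoted $S\vee S'$. A system \emph{on} a tuple $x$ is one whose words are those of $x$. We shall use the following observation.
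\begin{enumerate}
\item[$(*)$] If two oriented edges are equivalent and one does not end at a cut, then neither does the other, and the edges which follow them are equivalent.
\end{enumerate}

\begin{lemma}\label{lemma:arcs}
Every piece is equivalent to a piece which has an endpoint of $S$ at one end. In particular there are at most twice as many arcs as endpoints. If a subpath contains an edge of a piece of length at most $\ell$, then a composition of pairings takes it to a subpath at distance at most $\ell$ from an endpoint.
\end{lemma}

\begin{proof}
A shortest composition taking an end of the piece to an endpoint is defined on the whole piece. For the last statement, apply these pairings in turn to the subpath. If at some stage it does not fit into the next base, then it contains an end of that base.
\end{proof}

\begin{lemma}\label{lemma:restrict}
Let $A$ be a finite collection of edge-disjoint subpaths in a system $S$. There are finitely many pairings between subpaths of members of $A$ which match $S$-equivalent oriented edges, and which generate the $S$-equivalence of unoriented edges of $A$.
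\end{lemma}

\begin{proof}
Adjoin a separate copy of each member of $A$, paired with the original. We delete the original words one edge at a time, without changing the relation on the remaining edges or increasing the number of pairings.

Let $e$ be the last edge of a word. A pairing with $e$ in both bases is either the identity, which we discard, or reverses a subpath, in which case we restrict it to a pairing between the two halves and omit the middle edge. Now choose a pairing $\gamma$ whose base $J$ containing $e$ is longest, if there is one. Any other base $J'$ containing $e$ lies in $J$. Replace it by $\gamma(J')$, by composing its pairing with $\gamma$. Then $e$ lies only in $J$, and we may delete $e$ and shorten $\gamma$ by one edge.
\end{proof}

\subsection{Long pairings}

\begin{prop}\label{prop:chain}
For each $n$-tuple $x$ in $G^+$ there are systems $F_j=F_j(x)$ on $x$, for $j\ge0$, each obtained from the previous one by adding pairings and marks, such that:
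\begin{enumerate}
\item The number of pairings and marks in $F_j$ is bounded in terms of $n$ and $j$.
\item Each piece of $F_{j-1}$, of length $\ell$ say, is a union of pieces of $F_j$ of length at most $\lceil\ell/j\rceil$.
\item Let $\gamma$ be a pairing on $x$ of length at least $\ell/j$, where $\ell$ is the greatest length of a piece of $F_{j-1}$ sharing an edge with one of its bases. Then $\gamma$ matches $F_j$-equivalent oriented edges.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F_0$ have no pairings, and suppose that $F_{j-1}$ has been constructed. We arrange (2) by marking one piece of each arc. In (3) there are boundedly many possibilities for $\ell$. Fix one, and put $m=\lceil\ell/j\rceil$. The pairing $\gamma$ is a union of pairings of length $m$, and by Lemma \ref{lemma:arcs} we may move the bases of these into the $2\ell$-neighbourhoods of endpoints. So it suffices to show that, for words $U$ and $V$ of length at most $4jm$, the identifications made by all pairings of length $m$ from $U$ to $V$ follow from boundedly many pairings.

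Choose boundedly many subwords $B$ of $U$, of length $\lceil m/2\rceil$, so that every subword of length $m$ contains one of them. Divide the occurrences of each $B$ in $V$ into boundedly many groups, so that within a group the starting points differ by at most $|B|/2$. Each occurrence extends to a maximal pairing from $U$ to $V$.

Consider a group with more than one member. The least period $p$ of $B$ is then at most $|B|/2$, and by the theorem of Fine and Wilf \cite{fw} the starting points are congruent modulo $p$. Let $I\subset U$ be the maximal $p$-periodic subword containing $B$, and $I'\subset V$ the one containing these occurrences. A maximal pairing can leave $I$ or $I'$ only if it aligns their left ends or their right ends, and this happens for at most two members of the group. The identifications made by the other members follow from any one of them and the shifts of $I$ and $I'$ by $p$.
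\end{proof}

\subsection{Free subsystems}\label{section:free}

We now pass to the ultrapower $\Gamma$ of $G^+$. Words may have infinite length, but a system still has finitely many words, pairings and marks, and hence finitely many arcs. Fix a tuple $x$ in $\Gamma$, with systems $F_j$ as in Proposition \ref{prop:chain}.

A system $T$ on $x$ is \emph{admissible} if $T\le F_j$ for some finite $j$. A pairing $\gamma$ on $x$ is \emph{long} for $T$ if every piece of $T$ sharing an edge with its bases has length $O(|\gamma|)$. It is \emph{blocked} if, at each of its two ends, either one of the bases ends at a cut of $T$, or the letters following the two bases are different.

\begin{lemma}\label{lemma:admissible}
Adding a long blocked pairing to an admissible system gives an admissible system.
\end{lemma}

\begin{proof}
For all large finite $j$ the pairing matches $F_j$-equivalent edges, by Proposition \ref{prop:chain}. The ends of its bases are cuts of $F_j$ by $(*)$, and for the same reason so are all the cuts of the new system.
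\end{proof}

\begin{definition}
Let $T$ be a system on $x$, and let $T\le R$. An edge $e$ of an infinite piece $a$ of $T$ is \emph{private} if every edge which is $R$-equivalent to $e$, and lies in a piece of $T$ of length $O(|a|)$, is $T$-equivalent to $e$. We say that $T$ is \emph{free} in $R$ if all but $o(|a|)$ edges of each infinite piece $a$ are private.
\end{definition}

This depends only on the relation induced by $R$ on the edges of $x$, and it remains true if $R$ is replaced by a system between $T$ and $R$. In a piece of $R$ inside $a$, either all edges are private or none are. A private piece is not $R$-equivalent to any other piece in $a$, nor to any piece in another arc of $T$ of length $O(|a|)$. So if $T$ is free in $R$, then $a$ consists of finitely many private pieces of length comparable to $|a|$, and subpaths of total length $o(|a|)$.

\begin{prop}\label{prop:free}
Let $T_0$ be a system on $x$, and let $S$ be any system containing the words of $x$. By adding finitely many long blocked pairings to $T_0$, one at a time, we can obtain a system $T$ which is free in $S\vee T$. In particular, if $T_0$ is admissible then so is $T$.
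\end{prop}

\begin{proof}
By Lemma \ref{lemma:restrict} we may assume that $S$ is a system on $x$. Start with $T=T_0$, and write $R=S\vee T$ throughout. We proceed in rounds, in which some infinite arcs $a$ are declared \emph{finished}. All but $o(|a|)$ edges of a finished arc $a$ will be private, and all unfinished arcs will have length $o(|a|)$. We stop when every infinite arc is finished.

At the start of a round, let $A$ consist of one piece from each unfinished arc. By Lemma \ref{lemma:restrict}, the relation induced by $R$ on $A$ is generated by non-identity pairings $\gamma_1,\ldots,\gamma_r$, which we consider in order of decreasing length. If all the currently unfinished arcs have length $O(|\gamma_s|)$, then extend $\gamma_s$ as far as possible in both directions within the members of $A$, add it to $T$, and pass to $\gamma_{s+1}$. The pairing added is long and blocked. It does not affect the finished arcs or their private edges.

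Otherwise, declare finished every arc $a$ with $|\gamma_s|=o(|a|)$, and end the round. This is allowed, because an edge of $a$ is private unless it is $T$-equivalent to an edge in a base of one of $\gamma_s,\ldots,\gamma_r$, and there are $o(|a|)$ such edges. If we run out of pairings, then all the remaining infinite arcs may be declared finished. So each round but the last finishes an arc, and it is enough to bound the number of finished arcs independently of the round.

Take two directed copies of each word of $x$, one for each direction, and identify $R$-equivalent directed edges. This gives a directed graph $\Delta$. Gluing two subpaths together lowers the Euler characteristic by at most one, so initially $\chi(\Delta)$ has a finite lower bound. Each $\gamma_s$ matches edges which are already identified, so extending it changes $\Delta$ by folds, and folds do not lower $\chi$. The sum over all vertices of the outdegree minus one is $-\chi(\Delta)$, and similarly for indegrees, and only the ends of words can give vertices of indegree or outdegree zero. Hence the vertices which do not have exactly one incoming and one outgoing edge have bounded total valence.

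These vertices, and the images of the endpoints of $T_0$, divide $\Delta$ into boundedly many directed paths. Reversal is a symmetry of $\Delta$, so each such path has at most one edge equivalent to its own reverse. Subdivide at the ends of these edges too, and call the resulting paths \emph{branches}. Their number is bounded independently of the round. As the pairings added are blocked, every cut of $T$ maps to an end of a branch, so every arc of $T$ runs over a sequence of whole branches.

For each finished arc, choose a branch containing the image of one of its private edges. If distinct finished arcs $a,a'$ with $|a'|\le|a|$ had the same branch, then a private edge of $a$ would be $R$-equivalent to an edge of $a'$. This is impossible, and the required bound follows.
\end{proof}

\section{Replacing arcs by free letters}\label{section:replacement}

Given a system $S$, assign to each infinite arc a new free letter, with the same initial and terminal objects. A \emph{new} letter is one which does not occur in any of the data chosen so far. For a subpath $u$ which is a union of pieces, let $u_S\in\Gamma$ be the value of the word obtained by replacing each infinite piece by its letter, or the inverse of its letter. Finite pieces are left as they are. This word is reduced.

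We say that two tuples are \emph{automorphic} if an automorphism of $\Gamma$ takes one to the other. They then satisfy the same formulas. Different choices of new letters give automorphic tuples. A statement holds for \emph{all large} $S$ if it holds for all $S\ge S_0$, for some system $S_0$.

\begin{theorem}\label{theorem:replace}
Let $\phi$ be a formula and $z$ a tuple in $\Gamma$. For all large $S$,
\[ \Gamma\models\phi(z)\iff\Gamma\models\phi(z_S). \]
\end{theorem}

If three reduced words form a triangle, then we may pair the segments $A,B,C$ in \eqref{eq:tripod}. The remaining segments are finite, so
\begin{equation}\label{eq:hom}
(u_1u_2)_S=(u_1)_S(u_2)_S\qquad\text{for all large } S,
\end{equation}
where on the left $u_1u_2$ stands for the reduced word of the product. In the other direction, sending each new letter to the value of its arc defines an endomorphism of $\Gamma$ taking $z_S$ to $z$. So the theorem holds for equations. The formulas for which it holds are closed under negation and conjunction.

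For the rest of this section we assume the theorem for $\phi(x,y)$, and prove it for $\psi(x)=\exists y\,\phi(x,y)$. If $\phi(x,y)$ holds, then $\phi(x_S,y_S)$, and hence $\psi(x_S)$, holds for all large $S$. So we fix a tuple $x$ such that
\begin{equation}\label{eq:cofinal}
\text{for every system $S_0$ there is an $S\ge S_0$ with } \Gamma\models\psi(x_S),
\end{equation}
and we must show that $\psi(x)$ holds.

\subsection{Changing the basis}

Suppose that $T$ is free in $R$. Let $H$ be the subgroup generated by $G$ and the free letters used so far, including those in the words of $R$. Write $t_a$ for the letters of the infinite arcs of $T$, and $r_\rho$ for those of $R$. Let
\[ v\colon H*\F(t_a)\to H*\F(r_\rho) \]
be the homomorphism which is the identity on $H$ and sends $t_a$ to $a_R$. We write $\|U\|$ for the length of the reduced word of $U$ when each of the letters $t_a$, $r_\rho$ is counted with the length of its arc. By \eqref{eq:tripod}, $\|UU'\|\le\|U\|+\|U'\|+D$.

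List the infinite arcs of $T$ as $a_1,\ldots,a_m$ in order of increasing length, and write
\begin{equation}\label{eq:private}
a_j=\alpha_j\rho_j\beta_j,
\end{equation}
where $\rho_j$ is a private piece of length comparable to $|a_j|$. Let $C$ be the set of letters $r_\rho$ other than the $r_{\rho_j}$.

\begin{lemma}\label{lemma:basis}
The map $v$ extends to an isomorphism $H*\F(t_a)*\F(C)\to H*\F(r_\rho)$ which fixes $C$. Furthermore, $\|v(U)\|\ge(1-o(1))\|U\|$, uniformly for $U\in H*\F(t_a)$.
\end{lemma}

\begin{proof}
The words $\alpha_j$ and $\beta_j$ contain no piece equivalent to $\rho_l$ with $l\ge j$. So the change of generators is triangular, which gives the first statement.

For the second, use induction on the number of arcs occurring in $U$. Let $L$ be the greatest length of one of them, and write $U=\kappa_0 t_1\kappa_1\cdots t_n\kappa_n$ as a reduced word. Here the $t_i$ are the letters, or inverse letters, of length comparable to $L$. Write $v(t_i)=p_i\mu_is_i$, where $\mu_i$ runs from the first to the last letter of an infinite private piece. Then $\|p_i\|$ and $\|s_i\|$ are $o(L)$.

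None of these private letters occurs in $s_iv(\kappa_i)p_{i+1}$. The last letter of $\mu_i$ can therefore cancel only if $t_{i+1}=t_i^{-1}$ and $s_iv(\kappa_i)s_i^{-1}=1$. This is impossible, as $v$ is injective and $U$ is reduced. So no letter of any $\mu_i$ cancels, and
\[ \|v(U)\|\ge\sum_{i=1}^n\big(\|t_i\|-o(L)\big)+\sum_{i=0}^n\big(\|v(\kappa_i)\|-o(L)\big). \]
The inductive hypothesis applies to the $\kappa_i$.
\end{proof}

\subsection{A formal witness}\label{section:witness}

We first use \eqref{eq:cofinal} to find a single tuple which satisfies $\psi$ and carries all the admissible systems on $x$.

\begin{lemma}\label{lemma:prime}
There is a tuple $x'$ satisfying $\psi$, whose reduced words are obtained by relabelling the edges of $x$ without changing the objects, such that:
\begin{enumerate}
\item Oriented edges with the same label in $x'$ have the same label in $x$.
\item For each admissible $T$, equivalent oriented edges have the same label in $x'$, and finite pieces have the same labels in $x'$ as in $x$.
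\end{enumerate}
\end{lemma}

\begin{proof}
By saturation it suffices to arrange this with (2) required only for $T\le F_j$, for each finite $j$. Take $S\ge F_j$ such that $\psi(x_S)$ holds. Give each $S$-class of edges in an infinite arc its own new letter. The resulting words are reduced and satisfy (1) and (2). They are obtained from $x_S$ by replacing the letter of each arc by a product of distinct new letters, so the tuple is automorphic to $x_S$.
\end{proof}

By (2), we may regard an admissible system as a system on $x'$, and then $x'_T=x_T$. Choose $y'$ such that $\phi(x',y')$ holds. By the inductive hypothesis there is a system $Q$ such that $\phi(x'_R,y'_R)$ holds for all $R\ge Q$. Let $H$ be generated by $G$ and the free letters in $x$ and in the words of $Q$.

By Lemma \ref{lemma:restrict}, the relation induced by $Q$ on $x'$ is generated by finitely many pairings. By (1) these also form a system $S_Q$ on $x$. Call an admissible system $T$ \emph{good} if it is free in $S_Q\vee T$, or equivalently, as a system on $x'$, in $Q\vee T$. Good systems exist by Proposition \ref{prop:free}.

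For admissible $T$ put $A_T=H*\F(t_a)$. If $T\le T'$, then writing arcs of $T$ in terms of arcs of $T'$ gives a \emph{refinement} homomorphism $A_T\to A_{T'}$. For good $T$, let $M_T$ be generated by $H$ and the letters of the infinite arcs of $Q\vee T$. By Lemma \ref{lemma:basis} we may write
\[ M_T=A_T*\F(C_T),\qquad (x',y')_{Q\vee T}=(x_T,W_T). \]
If $T\le T'$ are good, then refinement gives a homomorphism
\[ h\colon A_{T'}*\F(C_T)\to M_{T'}, \]
which is the identity on $A_{T'}$ and takes the image of $W_T$ to $W_{T'}$.

\begin{lemma}\label{lemma:stable}
There is a good $T$ such that $h$ is an isomorphism for all good $T'\ge T$.
\end{lemma}

\begin{proof}
Consider the pieces of $Q\vee T$ before any further middle edges are marked, and let $N_T\le M_T$ be generated by $H$ and their values in $M_T$. The value of an infinite such piece is either a letter, or an involution $rsr^{-1}$ with $r$ a letter and $s\in H$. Different classes of pieces use different letters. So $N_T$ is the free product of $H$ and the cyclic groups generated by these values. It contains the free factor $A_T$ of $M_T$, so by Kurosh's theorem $N_T=A_T*B_T$. Here $B_T$ is a free product of $p$ copies of $\Z$ and $q$ copies of $\Z/2\Z$, where $p+q=|C_T|$, and the generators $rsr^{-1}$ represent the $q$ conjugacy classes of involutions in $B_T=N_T/\langle\!\langle A_T\rangle\!\rangle$.

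We claim that $N_{T'}$ is generated by $A_{T'}$ and the image of $N_T$. Say that a cut of $Q\vee T'$ is \emph{reached} if the value of the initial segment ending there lies in the subgroup which these generate. The endpoints of $Q$ and of $T'$ are reached. A pairing takes reached cuts to reached cuts, since the ends of its bases are reached and paired segments have the same value. So every cut is reached, apart from those arising from further middle edges, and the claim follows.

We thus have epimorphisms $B_T\to B_{T'}$, and by abelianizing we see that neither $p$ nor $p+q$ increases. Choose a good $T$ for which $2p+q$ is least. For good $T'\ge T$, the numbers $p$ and $q$ do not change. The group $B_T$ is Hopfian, so $B_T\to B_{T'}$ is an isomorphism. It follows that each generator $r's'r'^{-1}$ of $N_{T'}$ is conjugate in $N_{T'}$ to the image of some $rsr^{-1}$. As $H$ is malnormal in $M_{T'}$, we have $r'\in N_{T'}\bar rH$, where $\bar r$ is the image of $r$. Hence $h$ is surjective.

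Finally, $|C_T|=|C_{T'}|$, and a surjective endomorphism of $A*\F_n$ which is the identity on $A$ is injective. To see this, represent it by a map of graphs of groups with one vertex group $A$ and $n$ loops, and factor the map into folds \cite{stallings,bf}. The first fold which is not injective on fundamental groups would lower the first Betti number of the underlying graph, and no later fold could raise it again.
\end{proof}

Fix this $T$, and put $R=Q\vee T$, $C=C_T$ and $W=W_T$. We do not distinguish an element of $A_T*\F(C)$ from its images under refinement. Lemma \ref{lemma:stable} then says that
\begin{equation}\label{eq:formal}
\Gamma\models\phi(x_{T'},W),\quad\text{with $W$ regarded in $A_{T'}*\F(C)$, for all good } T'\ge T.
\end{equation}
Our witness for $\psi(x)$ will be obtained by substituting the arcs of $x$ into $W$.

\subsection{Tame expressions}

An \emph{expression} $U$ is an element of $A_{T'}*\F(C)$, for some admissible $T'\ge T$, with a choice of initial and terminal objects. We write $U(x)$, $U(x')$ and $U(x_S)$ for the results of replacing each $t_a$ by the value of $a$ in $x$, by its value in $x'$, and by $a_S$ respectively. Here $S\ge T'$, and the letters of $C$ are unchanged. These operations are compatible with refinement.

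\begin{definition}
An expression $U$ is \emph{tame} if $U(x)_S=U(x_S)$ for all large $S$.
\end{definition}

The letters $t_a$ and the finite words for $H*\F(C)$ are tame. By \eqref{eq:hom}, so are finite products of tame expressions and their inverses. This does not cover $W$, which may have infinitely many factors. We need to control the cancellation between them, and we do so by comparison with $x'$.

\begin{lemma}\label{lemma:length}
Let $U$ be tame, and suppose that $U(x)\in H$. After refinement, $U$ involves no letter of $C$, and $|U(x')|\le2|U(x)|$.
\end{lemma}

\begin{proof}
Put $u=U(x)$. By Proposition \ref{prop:free}, we may refine $T'$ so that it is free in a system $S$ with $u_S=U(x_S)$. The element $u_S$ involves no letter of $C$, so by the first part of Lemma \ref{lemma:basis} neither does $U$. By the second part, $(1-o(1))\|U\|\le\|u_S\|=|u|$. On the other hand, $|U(x')|$ exceeds $\|U\|$ by at most $2D$ for each occurrence of a letter $t_a^{\pm1}$, and each such occurrence contributes an infinite amount to $\|U\|$.
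\end{proof}

Use the notation \eqref{eq:private} for $T\le R$. For a subpath $\sigma$ which is a union of pieces of $R$, define a word $\theta(\sigma)$, usually not reduced, as follows. Keep the finite pieces, replace each infinite piece whose letter lies in $C$ by that letter, and replace each occurrence of $\rho_j$ by
\[ \theta(\rho_j)=\theta(\alpha_j)^{-1}\,a_j\,\theta(\beta_j)^{-1}, \]
where $a_j$ is spelled as in $x$. Inverse pieces are replaced by inverse words. The recursion has depth at most $m$. We call the subwords $a_j^{\pm1}$ produced in this way \emph{copies}. Reading each copy as $t_{a_j}^{\pm1}$ turns $\theta(\sigma)$ into an expression, namely $\sigma_R$. In particular $\theta(y')$ represents $W$.

\begin{prop}\label{prop:tame}
The expression $W$ is tame.
\end{prop}

\begin{proof}
We show by induction on $j$ that $\theta(\sigma)$ is tame if $\sigma$ contains no occurrence of $\rho_l^{\pm1}$ with $l>j$. By Lemma \ref{lemma:restrict}, the $R$-equivalence of edges of $\sigma$ is generated by finitely many pairings within $\sigma$.

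If $j=0$, then $\theta(\sigma)$ is a reduced word containing no copies. Choose an edge in each infinite arc of $R$, and identify its occurrences in $\sigma$ with the corresponding letters of $\theta(\sigma)$. The pairings within $\sigma$ induce pairings on $\theta(\sigma)$ with finitely many classes of edges. If we mark the ends of one edge in each class, then all pieces have length one. So $\theta(\sigma)_S=\theta(\sigma)$ for all large $S$, as required.

Now let $j\ge1$, and put $L=|a_j|$.

\begin{claim}\label{claim:backtrack}
Let $\tau$ be a subpath of $\sigma$ running from the start of one occurrence of $\rho_j^{\pm1}$ to the end of the next. Realize $\theta(\tau)$ as a path in $P^+$. Let $p$ be the initial point of its first copy of $a_j^{\pm1}$, and let $m_0$ be the point of this copy three quarters of the way along $\rho_j^{\pm1}$. Then $m_0\in[p,q]$ for every vertex $q$ of the path after this copy.
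\end{claim}

\begin{proof}
Call a vertex of $\theta(\tau)$ \emph{accessible} if it is not in the interior of a copy, or if it corresponds to a cut of some $F_i$ with $i$ finite. The subword between two accessible vertices is a finite product of finite words, subwords of copies between cuts, and words $\theta(\sigma')^{\pm1}$ to which the inductive hypothesis applies. It is therefore tame.

Construct a second path, by spelling each copy as in $x'$ and replacing each letter of $C$ by the word of its arc. Write $q'$ for the vertex of the second path corresponding to $q$. Under this change $\theta(\rho_l)$ becomes a word with the same value as $\rho_l$. So we may realize $\tau$ as an interval in such a way that the second path passes through its cuts. Lemma \ref{lemma:length} gives
\begin{equation}\label{eq:compare}
d(q_1',q_2')\le 2d(q_1,q_2)
\end{equation}
whenever $q_1,q_2$ are accessible and the label of $[q_1,q_2]$ has value in $H$.

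Call a copy \emph{large} if its length is comparable to $L$. If $|a_l|$ is comparable to $L$, then $\rho_l$ occurs in none of $\alpha_1,\beta_1,\ldots,\alpha_j,\beta_j$, because it is private. So every large copy comes directly from a piece of $\tau$. In the second path, the copy is an interval which contains that piece, with the same orientation. Let $\rho$ be the first piece of $\tau$. As $\tau$ is an interval, only finitely many large copies come within distance $L$ of $\rho$ in the second path. Let $N$ be their number.

A vertex $q'$ which does not belong to a large copy is within $o(L)$ of a cut of $R$ on $\tau$ or on a large copy. The cuts of $R$ on a given large copy are all within $o(L)$ of finitely many points, and $\rho$ has no cuts in its interior. So there is a finite set $Z$ such that any such $q'$ within $L/2$ of $\rho$ is within $o(L)$ of $Z$, or of the part of $\tau$ after $\rho$.

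Suppose that the claim fails. For each point $m$ of the first copy beyond $m_0$, let $q(m)$ be the last vertex of the path before $m$ first ceases to lie on $[p,q]$, as $q$ moves along the path from the end of this copy. By (I1), if $m$ is further along the copy than $\tilde m$, then $q(m)$ is no later than $q(\tilde m)$. By (I2), $d(m,q(m))\le D+1$. Moreover $[m,q(m)]$ contains no free letter. Indeed, appending a letter to a reduced word either adds or cancels a final free letter, or changes only the part after the last free letter.

By Proposition \ref{prop:chain}(2), for some real $\delta>0$ we can choose accessible points $m_1,\ldots,m_{N+1}$ of the first copy, lying between $m_0$ and the end of $\rho_j^{\pm1}$ and listed in decreasing order, such that the $m_s'$ are at least $\delta L$ from each other, from $Z$, and from the end of $\rho$. Let $\e>0$ be a sufficiently small real number. If $q(m_s)$ is accessible put $q_s=q(m_s)$, and otherwise let $q_s$ be an accessible vertex of the same copy within $\e L$ of it. By \eqref{eq:compare},
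\[ d(m_s',q_s')\le3\e L. \]
Hence each $q_s$ belongs to a large copy other than the first. Two of them, $q_s$ and $q_u$ with $s<u$, belong to the same one.

This copy contains a piece $[e_0,e_1]$ of $\tau$ of length comparable to $L$, which comes after $\rho$. The points $m_s'$ and $m_u'$ are closer to $e_0$ than to $e_1$ by the length of this piece. So $q_s'$ and $q_u'$ precede $e_1$ in the copy. Also
\[ d(q_u',e_1)-d(q_s',e_1)\ge d(m_u',m_s')-7\e L\ge(\delta-7\e)L. \]
Thus $q_u$ precedes $q_s$ in the copy by more than $2\e L$, and so $q(m_u)$ is earlier than $q(m_s)$. This is a contradiction.
\end{proof}

The claim also applies to $\tau^{-1}$. So the interval from the start of one copy of $a_j^{\pm1}$ to the end of the next contains the middle halves of both of their subpaths $\rho_j^{\pm1}$, in the right order and with the right orientations. These middle halves are infinite, so by Lemma \ref{lemma:overlap} and induction there is one interval containing all of them.

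Fix an oriented edge $e$ at the middle of $\rho_j$. A \emph{gap} is a subpath of $\sigma$ from one occurrence of $e^{\pm1}$ to the next, including both. Each copy of $a_j^{\pm1}$ in $\theta(\sigma)$ has a point corresponding to the initial vertex of $e$. The interval $u$ from the first to the last of these points passes through all of them in order. They divide it into segments, one for each gap, and the label of a segment depends only on the sequence of $R$-classes of oriented edges in its gap. We choose $e$ so that its initial vertex is a cut of some $F_i$, which is possible with $e$ in the middle third of $\rho_j$. Each segment is then the reduced word of a tame expression, as at the start of the proof of Claim \ref{claim:backtrack}.

The pairings within $\sigma$ take each gap to one of finitely many gaps. Indeed, try to move its first edge to a fixed occurrence of $e^{\pm1}$. Either we succeed, or at some stage the gap contains an end of a base. Each of these pairings induces a pairing on $u$, between the unions of the segments whose gaps lie in its bases. Take a system containing these pairings, in which finitely many representative segments are also paired with their own reduced words. For all larger $S$, the ends of all the segments are cuts, and $u_S$ is the corresponding product of the values of the representatives. As finitely many tame expressions are involved, the expression giving $u$ is tame.

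The parts of $\theta(\sigma)$ before the first point and after the last are tame by the inductive hypothesis. So $\theta(\sigma)$ is tame, and the induction is complete.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{theorem:replace})]
Put $y=W(x)$. By the inductive hypothesis and Proposition \ref{prop:tame}, there is a system $S$ such that for all $S'\ge S$,
\[ \Gamma\models\phi(x,y)\iff\Gamma\models\phi(x_{S'},y_{S'}),\qquad\text{and}\qquad y_{S'}=W(x_{S'}). \]
By Proposition \ref{prop:free} there is an admissible $T'\ge T$ which is free in $S'=S\vee S_Q\vee T'$. In particular $T'$ is good. By Lemma \ref{lemma:basis}, there is an automorphism of $\Gamma$ fixing $H*\F(C)$ and sending $t_a$ to $a_{S'}$ for every infinite arc $a$ of $T'$. It takes $(x_{T'},W)$ to $(x_{S'},y_{S'})$. Now \eqref{eq:formal} shows that $\phi(x,y)$ holds, and therefore so does $\psi(x)$.
\end{proof}

\section{Random subgroups}\label{section:proof}

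We return to ordinary words, and first give a deterministic criterion for a tuple to behave like a tuple of free letters.

\begin{definition}
A tuple $w=(w_1,\ldots,w_k)$ in $G^+$ is \emph{$j$-generic} over a tuple $g$ if each $|w_i|\ge j$, and no subword of $w_i$ of length at least $|w_i|/j$
\begin{enumerate}
\item has a second occurrence in $w_1^{\pm1},\ldots,w_k^{\pm1}$, or
\item occurs in a word of $g$, in either direction, at distance at most $j|w_i|$ from an endpoint of $F_j(g)$.
\end{enumerate}
\end{definition}

\begin{prop}\label{prop:deterministic}
For every formula $\phi(x;y)$ there is a $j$ with the following property. If $w$ is $j$-generic over $g$, and $t$ is a tuple of distinct free letters not occurring in $g$, then
\[ G^+\models\phi(w;g)\iff G^+\models\phi(t;g). \]
\end{prop}

\begin{proof}
If not, an ultraproduct of counterexamples gives tuples $w,g,t$ in $\Gamma$ for which the equivalence fails, although $w$ is $j$-generic over $g$ for every finite $j$. Choose $S$ large enough for Theorem \ref{theorem:replace} to apply to both $(w,g)$ and $(t,g)$. Apply Proposition \ref{prop:free} to the tuple $(w,g)$, starting from the system with no pairings, to obtain a system $T$ which is free in $R=S\vee T$.

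We claim that all the pairings added have both bases in $g$. Consider the first one, $\gamma$, which has a base in some $w_i$. At that stage $w_i$ is a single piece, so $|w_i|=O(|\gamma|)$. By condition (1), the other base lies in $g$. By Lemma \ref{lemma:admissible}, the system constructed so far on $g$ is admissible for $g$. So for some finite $j$, this base meets only pieces of $F_j(g)$ of length $O(|w_i|)$. By Lemma \ref{lemma:arcs} its label occurs within $O(|w_i|)$ of an endpoint of $F_j(g)$, contradicting condition (2).

Thus the $w_i$ are distinct infinite arcs of $T$, none of which occurs in $g$. By Lemma \ref{lemma:basis}, both $(w_R,g_R)$ and $(t_R,g_R)=(t,g_R)$ are automorphic to $(t,g_T)$. By the choice of $S$, the formulas $\phi(w;g)$ and $\phi(t;g)$ have the same truth value, a contradiction.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{theorem:main})]
First let $w$ consist of independent walks of the same length $n$ with non-elementary step distributions, and let $g$ be a tuple in $G^+$. Take $j$ from Proposition \ref{prop:deterministic}. Let $\cW$ be the set of subwords of $g$ of length between $\kappa n/j$ and $bn$ which lie at distance at most $jbn$ from an endpoint of $F_j(g)$. By Proposition \ref{prop:chain}(1), $|\cW|$ is at most a constant times $n^2$, and the constant does not depend on $g$. So by Proposition \ref{prop:walk}, $w$ is $j$-generic over $g$ with probability at least $1-Kc^n$, and in that case
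\begin{equation}\label{eq:plus}
G^+\models\phi(w;g)\iff G^+\models\phi(t;g).
\end{equation}

We deduce that $G*\F_l$ is an elementary subgroup of $G^+$ for each $l\ge0$. Suppose that an element of $G^+$ satisfies a formula with parameters in $G*\F_l$. It is a word in elements of $G*\F_l$ and finitely many further free letters. By \eqref{eq:plus}, it still satisfies the formula in $G^+$ when these letters are replaced by suitable elements of $G$. This is the Tarski--Vaught criterion. Hence, for $g$ in $G$, we may replace $G^+$ by $G$ on the left of \eqref{eq:plus} and by $G*\F_k$ on the right.

Now apply this to the formula $\phi(h_1x_1h_1',\ldots,h_kx_kh_k';y)$, with the $h_i$ and $h_i'$ as extra parameters. The map $t_i\mapsto h_it_ih_i'$ is an automorphism of $G*\F_k$ fixing $G$. So the same conclusion holds after multiplying each walk on both sides by arbitrary elements of $G$, with constants independent of these elements. Statement (2) follows by conditioning on all steps after the first $n$.

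For statement (1), choose non-elementary measures $\nu_i$ and $0<\lambda<1$ with $\mu_i\ge\lambda\nu_i$. We may draw each step of the $i$-th walk from $\nu_i$ with probability $\lambda$, and from a complementary measure otherwise. With probability at least $1-k(1-\lambda^m)^{\lfloor n/m\rfloor}$, each walk has $m$ consecutive steps drawn from $\nu_i$. Conditioning on the positions of the first such runs and on all the other steps, we obtain
\[ p(g)\le k(1-\lambda^m)^{\lfloor n/m\rfloor}+Kc^m. \]
Now take $m$ to be a small multiple of $\log n$.
\end{proof}

Theorem \ref{theorem:simple} is a special case of statement (2).

\begin{proof}[Proof (of Corollary \ref{cor:generic})]
Fix a non-elementary measure $\nu$. By the preceding proof there is an $n$ such that, for all $g$ and $h$, the walk $w_n$ of $\nu$ satisfies $\phi(w_nh;g)$ with positive probability whenever $\phi(x;g)$ defines a generic set $X$. So $G=E^{-1}X$, where $E$ is the support of $\nu^{*n}$. If $X$ is not generic, then each of its translates has limiting probability zero, so finitely many of them cannot cover $G$. This proves (1).

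By (1), the property in (2) is a first-order condition on the $k$ walks. So it suffices to verify it for the measure $\nu$, as it then holds for $t$ in $G*\F_k$ and Theorem \ref{theorem:main} applies. Take $j$ from Proposition \ref{prop:deterministic} for $\phi$. By Proposition \ref{prop:walk}, with probability tending to one all the walks have length at least $\kappa n$, and no word of length at least $\kappa n/2j$ occurs twice in them and their inverses. Suppose that this happens. If $w_i$ lies in a non-generic set defined by $\phi(x;g)$, then it is not $j$-generic over $g$. So it has a subword of length $\lceil\kappa n/j\rceil$ which occurs in $g$ within $(j+1)bn$ of an endpoint of $F_j(g)$. For different $i$, these occurrences overlap in fewer than $\kappa n/2j$ edges. Their number is therefore bounded independently of $n$, $k$ and $g$.

Finally, translates of generic sets are generic, and any two generic sets intersect. So a generic subgroup has only one coset. A definable subgroup of finite index is generic, since finitely many of its translates cover $G$.
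\end{proof}

\end{document}
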